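\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\pf}{\noindent\textit{Proof.} }
\newcommand{\eop}{\hfill$\square$\smallskip}

\begin{document}

\title{Ionization Bounds for the Pure Point Spectrum of Atoms and Molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the Coulomb Hamiltonian of $N$ electrons and fixed nuclei of total charge
$Z$, upper bounds on $N$ are derived from the existence of a single eigenvalue,
which may be embedded in the continuous spectrum. We show that a molecule has no
eigenvalue at all once $N$ is large. For atoms we lower the bound $N<4Z+1$ of
Lenzmann and Lewin to $N<2Z+2\sqrt Z+1$. We further prove that an atom with an
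eigenvalue of excitation energy $\cE$ satisfies $N\le Z+C(1+\cE)^{3/7}$, with a
similar estimate for molecules. Thus the ionization conjecture for atoms extends
to embedded and threshold eigenvalues of bounded excitation energy. The proof
combines a Virial theorem, whose commutator is positive outside a ball, with a
screening estimate valid in every state. The latter is obtained by moving a test
charge and counting the electrons around it.\\[0.9ex]
\textit{Key words.} Coulomb systems; embedded eigenvalues; ionization
conjecture.\\[0.5ex]
\textit{2020 Mathematics Subject Classification.} 81V45; 81V55; 81Q10.
\end{abstract}

\section{Introduction}

Let $R_1,\dots,R_M\in\mathbb R^3$ be the positions and $Z_1,\dots,Z_M>0$ the
charges of $M\ge1$ fixed nuclei, and put
\[
V(x)\doteq\sum_{k=1}^M\frac{Z_k}{|x-R_k|},\quad Z\doteq\sum_kZ_k,\quad
R\doteq\max_k|R_k|,\quad \alpha\doteq\min_k\frac{Z_k}{Z}.
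\]
The Hamiltonian of $N$ electrons is the self-adjoint operator
\[
H_N\doteq\sum_{j=1}^N\Big(-\frac12\Delta_j-V(x_j)\Big)+W,\qquad
W\doteq\sum_{i<j}\frac1{|x_i-x_j|},
\]
on $\mathfrak H_N\doteq\bigwedge^NL^2(\mathbb R^3;\mathbb C^2)$, with
$H_0\doteq0$. If $M=1$ we speak of an \textit{atom} and place the nucleus at the
origin, so that $R=0$ and $\alpha=1$. Unless stated otherwise, $Z\ge1$.

Let $E_N\doteq\inf\sigma(H_N)$. By the HVZ theorem,
$\sigma_{\mathrm{ess}}(H_N)=[E_{N-1},\infty)$. Hence $E_N$ decreases to
\[
E_*\doteq\inf_{N\ge0}E_N .
\]
If $E$ is an eigenvalue of $H_N$, we call $E-E_*$ its \textit{excitation energy}.
The purpose of this paper is to bound $N$, given only that $H_N$ has an
eigenvalue.

For \textit{discrete} eigenvalues the question is classical. Ruskai \cite{Ru} and
Sigal \cite{Si} showed that there are none for large $N$, and Lieb \cite{Li}
proved $N<2Z+M$. For atoms, $N\le Z+o(Z)$ was obtained in \cite{LSST} and
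$N\le Z+CZ^{5/7}$ in \cite{FS,SSS}. The \textit{ionization conjecture} is the
bound $N\le Z+CM$. Solovej \cite{So} proved it for Hartree--Fock atoms. A proof
for $H_N$, under the strict binding condition $E_N<E_{N-1}$, has recently been
announced in \cite{OAI}; we quote its statement from \cite[Section 9.2.2]{Xie}.
For other open problems concerning $H_N$, see \cite{Le}.

These results do not cover embedded eigenvalues, because removing an electron from
such a state may lower the energy. Embedded eigenvalues do occur: the ion
$\mathrm H^-$ has one of unnatural parity \cite{GP}. Froese and Herbst \cite{FH}
proved that no eigenvalue is positive. Lenzmann and Lewin \cite{LL} proved that an
atom has no eigenvalue if $N\ge4Z+1$, by a Virial argument with the weight
$|x|^3$. To our knowledge, this bound has not been improved, and for $M\ge2$ it has
remained open whether eigenvalues disappear for large $N$ at all.

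We answer the latter question affirmatively. If $H_N$ has an eigenvalue, then
\begin{equation}\label{mol}
N\le C\big(Z+R^{1/2}Z^{7/6}\big)
\end{equation}
with a universal constant $C$ (Corollary \ref{cor.mol}). For atoms,
\begin{equation}\label{atom}
N<2Z+2\sqrt Z+1
\end{equation}
(Corollary \ref{cor.atom}). To leading order, (\ref{atom}) is Lieb's bound, now
valid for the whole point spectrum.

Much more holds at low excitation energy. We prove that every eigenvalue $E$ of
$H_N$ obeys
\begin{equation}\label{main}
N\le Z+C_\alpha\Big[(1+E-E_*)^{3/7}+R^{1/2}(1+E-E_*)^{1/2}\Big],
\end{equation}
where $C_\alpha$ depends only on $\alpha$. This is the main result of the paper,
Theorem \ref{th.main}. For atoms the constant is universal and the last term is
absent. Therefore $N\le Z+O(1)$ for eigenvalues of bounded excitation energy,
including one at the bottom of the continuum, and $N\le Z+o(Z)$ for eigenvalues of
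excitation energy $o(Z^{7/3})$. The Pauli principle is indispensable here
\cite{BeLi}. For discrete eigenvalues, (\ref{main}) adds nothing to \cite{OAI}.
Our proof does not use that work.

We do not prove that $N\le Z+C$ holds for all eigenvalues of an atom at once, nor
do we remove $R$ from (\ref{mol}) and (\ref{main}). The following heuristic
example shows what obstructs the first statement. A thin shell of $2q$ electrons
around an ion of charge $q$ feels no net radial force. It has excess charge $q$
and excitation energy of order $q^{7/3}$. This matches both the exponent $3/7$ in
(\ref{main}) and, for $q=Z$, the factor $2$ in (\ref{atom}).

The strategy comes from the work of Bach, de Siqueira Pedra and Lakaev \cite{BPL}
on lattice Schr\"odinger operators. They split off a finitely supported part of
the potential, so that the rest has a positive commutator. They then use the
Virial theorem, which applies equally to embedded and isolated eigenvalues, to
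reduce matters to a count in the localized part. We apply this splitting to the
charges. The nuclei and the electrons close to them form the localized part. The
other electrons give a positive commutator, which is quadratic in their number.
What we count are electrons rather than eigenvalues, by means of the
Lieb--Thirring inequality.

The conjugate operator and its regularization are adapted from \cite{LL}.
Comparing screened potentials with multiples of $|x|^{-4}$ is an idea from
Thomas--Fermi theory \cite{BrLi}, and is central in \cite{So}. That a ground state
energy obeys a differential inequality in the position of a nucleus is known from
\cite{HO}. We combine these two ideas by applying the comparison principle to the
ground state energy with a movable test charge.

The material is arranged as follows:
\begin{itemize}
\item Section \ref{sec.gen} collects general facts, states the Virial theorem
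(Lemma \ref{virial}), and derives (\ref{mol}) and (\ref{atom}).
\item Section \ref{sec.scr} proves the screening estimate (Theorem \ref{screen}),
which holds in every state.
\item Section \ref{sec.main} combines the two to prove (\ref{main}), and deduces
a criterion for the absence of embedded eigenvalues (Corollary \ref{cor.emb}).
\item Three computations are deferred to the Appendix (Section \ref{app}).
\end{itemize}

\section{The Spectrum of $H_N$ -- General Facts}\label{sec.gen}

The constants $c,C$ are universal and $C_\alpha$ depends only on $\alpha$. They
may change from line to line. Note that $M\le1/\alpha$. We write $B(y,\ell)$ for
open balls and set
\[
d(x)\doteq\min_k|x-R_k| .
\]

A \textit{state} $\omega$ is a density matrix of finite kinetic energy on
$\mathfrak H_n$, for \emph{any} $n\ge0$. Unit vectors are identified with states.
Let $\gamma_\omega$ be the one-particle density matrix and $\rho_\omega$ the
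spin-summed density. The Lieb--Thirring inequality \cite{LS} gives
\begin{equation}\label{LT}
\Tr[-\Delta\,g\gamma_\omega g]\ge c\int(g^2\rho_\omega)^{5/3}
\end{equation}
for Lipschitz functions $0\le g\le1$. In particular,
$\rho_\omega\in L^1\cap L^{5/3}$. Define
\[
\cE(\omega)\doteq\omega(H_n)-E_*\ge0,\qquad
\Phi_\omega(y)\doteq V(y)-\int\frac{\rho_\omega(z)}{|y-z|}\,dz .
\]
Away from the nuclei, $\Phi_\omega$ is continuous and subharmonic, and it vanishes
at infinity. For a unit vector $\psi\in\mathfrak H_n$, let $\psi_x$ be the state
of the other $n-1$ electrons given that one electron is at $x$. It is obtained
from $\psi(x,\cdot)$ by summing over the spin of that electron and normalizing.

For any arrangement of nuclei of total charge $Z\ge1$,
\begin{equation}\label{E*}
-CZ^{7/3}\le E_*\le0 .
\end{equation}
Indeed, $H_n$ is a convex combination of translates of the atomic Hamiltonian of
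charge $Z$. The ground state energy of the latter is constant for $n\ge2Z+1$
\cite{Li}, and is at least $-CZ^2n^{1/3}$, by filling the hydrogen levels. We
also note that $n$ points in a ball of radius $L$ have Coulomb energy
$W\ge n(n-1)/(4L)$, so that
\begin{equation}\label{count}
n\le1+2\sqrt{LW}.
\end{equation}

Let $\varphi\in C^3([0,\infty))$ be nondecreasing, with
$\varphi(0)=\varphi'(0)=0$ and with $\varphi,\varphi',\varphi'',\varphi'''$
bounded. Put
\[
X(x)\doteq\varphi(|x|)\frac x{|x|},\qquad
J_X(x,y)\doteq\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^3}.
\]
As $X$ is the gradient of a convex function, $J_X\ge0$.

\begin{lemma}[Virial Theorem for $H_N$]\label{virial}
If $\psi$ is a normalized eigenvector of $H_N$, then
\[
\Big\langle\psi\,\Big|\sum_{i<j}J_X(x_i,x_j)\,\psi\Big\rangle\le
\int\Big(\frac14\varphi'''(|x|)-X\cdot\nabla V\Big)\rho_\psi .
\]
\end{lemma}

Let $J$ be the kernel obtained from the unbounded field $X(x)=|x|x$.

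\begin{lemma}[Positivity of the Pair Commutator]\label{pair}
One has $J\ge1/2$. Moreover, for distinct points $x_1,\dots,x_N\neq0$ and
$0<\lambda<1$,
\[
\sum_{i\ne j}J(x_i,x_j)\ge\sqrt\lambda\,N\Big(N-\frac1{1-\lambda}\Big).
\]
\end{lemma}

Both lemmata are proved in Sections \ref{app.vir} and \ref{app.pair}. For atoms,
Lemma \ref{virial} and the bound $J\ge1/2$ are due to \cite{LL}. The second bound
of Lemma \ref{pair} gains a factor $2$.

\begin{corollary}[Upper Bound on $N$, Atoms]\label{cor.atom}
Let $M=1$ and $Z>0$. If $H_N$ has an eigenvalue, then $N<2Z+2\sqrt Z+1$.
\end{corollary}

\pf Take $\varphi(r)=r^2/(1+r^2/\Lambda^2)$. Then $-X\cdot\nabla V\le Z$ and
$|\varphi'''|\le C/\Lambda$, and $0\le J_X\to J$ pointwise as $\Lambda\to\infty$.
By Lemma \ref{virial} and Fatou's lemma, the expectation of
$\sum_{i\ne j}J(x_i,x_j)$ is at most $2ZN$. Lemma \ref{pair} with
$\lambda=(1+\mu)^{-2}$ gives
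\[
N\le2Z(1+\mu)+1+\frac1{\mu(2+\mu)}<2Z+2Z\mu+1+\frac1{2\mu}.
\]
Choose $\mu=1/(2\sqrt Z)$. \eop

On the unit sphere $J$ is the Coulomb kernel, and $N$ points can be placed there
with energy at most $N^2/2-cN^{3/2}$ \cite{RSZ}. Hence a better pointwise bound on
$\sum J$ could only change the coefficient of $\sqrt Z$ and the constant term.

For molecules we let $X$ vanish on a ball containing the nuclei.

\begin{lemma}[Electrons Outside a Ball]\label{outer}
Let $S>0$ with $S\ge4R$, let $\Omega\subset B(0,S/2)$ be measurable, and put
\begin{equation}\label{Psi}
\Psi_\omega(y)\doteq V(y)-\int_\Omega\frac{\rho_\omega(z)}{|y-z|}\,dz .
\end{equation}
If $\psi$ is a normalized eigenvector of $H_N$, then
$\nu\doteq\int_{|x|\ge2S}\rho_\psi$ satisfies
\[
\nu(\nu-1)\le C\int_{|x|\ge S}
\Big(\frac1S+|x|^2\big|(\nabla\Psi_{\psi_x})(x)\big|\Big)\rho_\psi(x)\,dx .
\]
\end{lemma}

\pf Fix a smooth nondecreasing $\zeta$ with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on
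$[2,\infty)$. For $\Lambda\ge S$ take
$\varphi(r)=\zeta(r/S)\,r^2/(1+r^2/\Lambda^2)$. Then $|\varphi'''|\le C/S$ and
$|X(x)|\le|x|^2$, and both vanish for $|x|<S$. In Lemma \ref{virial}, pairs with
both electrons in $\Omega$ contribute nothing. Pairs with exactly one electron in
$\Omega$ contribute
\[
\int X(x)\cdot\big(\nabla\Psi_{\psi_x}-\nabla V\big)(x)\,\rho_\psi(x)\,dx .
\]
Moving this term to the right replaces $\nabla V$ by $\nabla\Psi_{\psi_x}$. Of the
remaining nonnegative terms we keep those with $|x_i|,|x_j|\ge2S$. For these,
$J_X\to J\ge1/2$ as $\Lambda\to\infty$. By Fatou's lemma and Jensen's inequality,
the lower limit of their expectation is at least $\nu(\nu-1)/4$. \eop

We now use the theorem of Froese and Herbst \cite{FH} that $H_N$ has no positive
eigenvalue. It applies because $V$ and $|x|^{-1}$ are each the sum of a compactly
supported function in $L^2(\mathbb R^3)$ and a smooth function $v$ for which $v$
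and $x\cdot\nabla v$ vanish at infinity. It is needed only in the next proof.

\begin{corollary}[Upper Bound on $N$, Molecules]\label{cor.mol}
If $H_N$ has an eigenvalue, then $N\le C(Z+R^{1/2}Z^{7/6})$.
\end{corollary}

\pf Let $\psi$ be a normalized eigenvector, with eigenvalue $E\le0$. Apply Lemma
\ref{outer} with $\Omega=\emptyset$ and $S=4R+Z^{-1/3}$. Since $1/S\le Z$, and
$|x|^2|\nabla V|\le2Z$ for $|x|\ge S$, we get $\nu\le1+C\sqrt{ZN}$.

By scaling, $H_N-W/2$ is unitarily equivalent to $1/4$ times a molecular
Hamiltonian of total charge $2Z$. Thus (\ref{E*}) and $E\le0$ give
$\langle\psi|W\psi\rangle\le CZ^{7/3}$. By (\ref{count}),
$N-\nu\le1+CS^{1/2}Z^{7/6}$. Adding the two bounds and solving for $N$ proves the
claim. \eop

\section{Screening Estimates}\label{sec.scr}

In the last proof the nuclei were left unscreened. To obtain (\ref{main}), we show
that the electrons near the nuclei neutralize them, up to an error independent of
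$Z$.

Let $w$ be a real function with $|w(x)|\le a/|x-y|$ for some $a$ and $y$. Put
\[
H^w_n\doteq H_n-\sum_{j=1}^nw(x_j),\quad E^w_*\doteq\inf_n\inf\sigma(H^w_n),\quad
\cE^w(\omega)\doteq\omega(H^w_n)-E^w_*\ge0 .
\]
By (\ref{E*}), $E_*^w$ is finite. For every $\delta>0$ there is a normalized
\emph{eigenvector} $\psi$ of some $H_n^w$ with $\cE^w(\psi)\le\delta$. To see this,
take the smallest $n$ with $\inf\sigma(H_n^w)\le E_*^w+\delta$. Either $n=0$, or
the HVZ theorem provides a ground state.

\begin{lemma}[Removing and Adding an Electron]\label{sumrule}
Let $\psi$ be a normalized eigenvector of $H_n^w$ and $\rho\doteq\rho_\psi$.
\begin{enumerate}
\item[(i)] For every bounded real Lipschitz function $g$,
\begin{multline*}
\frac12\Tr[-\Delta\,g\gamma_\psi g]+\int g^2\rho\,\cE^w(\psi_x)\,dx\\
=\int g^2\rho\,\big[\cE^w(\psi)+\Phi_{\psi_x}(x)+w(x)\big]\,dx
+\frac12\int|\nabla g|^2\rho .
\end{multline*}
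\item[(ii)] For every real $g\in C_c^\infty(\mathbb R^3)$ with $\|g\|_2=1$ and
every $p_0>0$,
\[
\frac{p_0^3}{6\pi^2}\Big[\int(\Phi_\psi+w)g^2-\frac{p_0^2+\|\nabla g\|_2^2}2
-\cE^w(\psi)\Big]\le\int g^2\rho\,\cE^w(\psi_x)\,dx .
\]
\end{enumerate}
\end{lemma}

The proof is given in Section \ref{app.sum}.

\begin{lemma}[Upper Bound on the Potential]\label{upper}
For every state $\omega$, every $y$ with $d(y)>0$ and every $t\ge2$,
\[
\Phi_\omega(y)\le C\Big(\frac1{d(y)^4}+\frac t{d(y)}\Big)+\frac{\cE(\omega)}t .
\]
\end{lemma}

\pf Put $P_t\doteq d^{-4}+t/d$, and note that $P_t\ge d^{-2}$. Fix a radial real
$g_0\in C_c^\infty(B(0,1))$ with $\|g_0\|_2=1$. Given $y$, let $\ell\doteq d(y)/8$,
$g(x)\doteq\ell^{-3/2}g_0((x-y)/\ell)$ and
$U_\omega(y)\doteq\int g^2\Phi_\omega$. By subharmonicity and Newton's theorem,
$\Phi_\omega(y)\le U_\omega(y)\le Z/d(y)$. Hence
\[
v_t(y)\doteq\sup_\omega\Big[U_\omega(y)-\frac{\cE(\omega)}t\Big],\qquad
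K\doteq\sup_{y,\ t\ge2}\frac{v_t(y)}{P_t(y)}
\]
are finite. We must bound $K$ by a universal constant, so we may assume $K\ge1$.
Fix $y$ and $t$ with $v\doteq v_t(y)\ge KP/2$, where $P\doteq P_t(y)$.

Let $w\doteq-t\,g^2*|x|^{-1}$. Then $-CP\le w\le0$ and
\[
\cE^w(\omega)=\cE(\omega)-tU_\omega(y)+tv .
\]
The definition of $K$, used with $2t$, gives
$U_\omega(y)\le2KP+\cE(\omega)/(2t)$. Therefore
$\cE(\omega)\le2\cE^w(\omega)+4tKP$. For $|x-y|\le4\ell$ we have
$P_{2t}(x)\le16P$, and so every state satisfies
\begin{equation}\label{u1}
\Phi_\omega(x)\le KP_{2t}(x)+\frac{\cE(\omega)}{2t}
\le18KP+\frac{\cE^w(\omega)}2 .
\end{equation}

Choose an eigenvector $\psi$ with $\cE^w(\psi)\le P$, and write $\rho=\rho_\psi$.
Then $U_\psi(y)\ge v-P/2\ge0$. By Newton's theorem, the mean of $\Phi_\psi$ over
the sphere $|x-y|=4\ell$ exceeds $U_\psi(y)$ by at least
$\frac3{4\ell}\int_{B(y,\ell)}\rho$. Thus (\ref{u1}) gives
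\[
\int_{B(y,\ell)}\rho\le C\ell KP .
\]
Insert (\ref{u1}), with $\omega=\psi_x$, into Lemma \ref{sumrule} (i). Since
$w\le0$ and $\ell^{-2}\le CP$,
\[
\int g^2\rho\,\cE^w(\psi_x)\,dx\le C\ell^{-3}KP\int_{B(y,\ell)}\rho
\le C\ell^{-2}(KP)^2 .
\]
On the other hand, take $p_0^2=KP/4$ in Lemma \ref{sumrule} (ii). The bracket
there is at least $3KP/8-CP$. Either $K\le8C$, and we are done, or the bracket is
at least $KP/4$. In the latter case $(KP)^{5/2}\le C\ell^{-2}(KP)^2$, whence
$KP\le Cd(y)^{-4}\le CP$. \eop

Let $W_s$ be the part of $W$ due to the pairs with $d(x_i),d(x_j)\ge s$.

\begin{lemma}[Energy Away from the Nuclei]\label{energy}
For every state $\omega$, every $0<s\le1$ and every $k$,
\begin{align}
\int_{d\ge s}\rho_\omega^{5/3}+\omega(W_s)
&\le C_\alpha\big(\cE(\omega)+s^{-7}\big),\label{k1}\\
\int_{d\ge s}\frac{\rho_\omega(x)}{|x-R_k|}\,dx
&\le C_\alpha\big(s^{-4}+s^3\cE(\omega)\big).\label{k2}
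\end{align}
\end{lemma}

\pf Let $Y$ be a finite subset of $\{d\ge s/2\}$, with Coulomb energy $W(Y)$, and
put $\Sigma_k\doteq\sum_{x\in Y}|x-R_k|^{-1}$. If $a,a'\ge s/2$ are the distances
of $x,x'$ to $R_k$, then $|x-x'|\le a+a'\le4aa'/s$. Hence
$\Sigma_k^2\le2\Sigma_k/s+8W(Y)/s$, which implies
\begin{equation}\label{k3}
\Sigma_k^2\le\frac4{s^2}+\frac{16}sW(Y).
\end{equation}
Applied to the electrons with $d\ge s$, this shows that (\ref{k2}) follows from
(\ref{k1}).

To prove (\ref{k1}) we may assume, by convexity, that $\omega$ is a unit vector
$\psi$. Write $\rho=\rho_\psi$. Put
$\vartheta\doteq\frac\pi2\min\{1,(2d/s-1)_+\}$ and $g\doteq\sin\vartheta$. For
$I\subset\{1,\dots,n\}$, multiply $\psi$ by
$\prod_{j\in I}g(x_j)\prod_{j\notin I}\cos\vartheta(x_j)$. The squared moduli of
these functions define a joint probability law for $I$ and the positions. Let
$Y\doteq(x_j)_{j\in I}$, and let $\psi_Y$ be the state of the other electrons given
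$I$ and $Y$. The IMS localization formula \cite{CFKS} reads
\begin{multline}\label{ims}
\cE(\psi)+\frac12\int|\nabla\vartheta|^2\rho\\
=\frac12\Tr[-\Delta\,g\gamma_\psi g]
+\mathbb E\Big[\cE(\psi_Y)+W(Y)-\sum_{x\in Y}\Phi_{\psi_Y}(x)\Big].
\end{multline}

Let $\sigma\doteq s/L$ with $L\ge2$, and
$p(x)\doteq\sigma\sum_k|x-R_k|^{-1}$. Lemma \ref{upper} on $\{d=\sigma\}$ and the
maximum principle give, for all $t\ge2$,
\[
\Phi_{\psi_Y}\le\Big[C\Big(\frac1{\sigma^4}+\frac t\sigma\Big)
+\frac{\cE(\psi_Y)}t\Big]\,p\qquad\text{on }\{d\ge\sigma\}.
\]
Choose $t=\Pi+2$, where $\Pi\doteq\sum_{x\in Y}p(x)=\sigma\sum_k\Sigma_k$. Using
(\ref{k3}), we find
\begin{align*}
\sum_{x\in Y}\Phi_{\psi_Y}(x)
&\le\cE(\psi_Y)+C\sigma^{-7}+C\Pi^2/\sigma\\
&\le\cE(\psi_Y)+C\sigma^{-7}+\frac{CM^2}L\Big(\frac1s+W(Y)\Big).
\end{align*}
Fix $L$ with $CM^2/L\le1/2$. Since $Y$ contains all electrons with $d\ge s$,
(\ref{ims}) and (\ref{LT}) yield
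\[
\int_{d\ge s}\rho^{5/3}+\langle\psi|W_s\psi\rangle
\le C_\alpha\big(\cE(\psi)+s^{-7}\big)+\frac C{s^2}\int_{s/2\le d\le s}\rho .
\]
By Young's inequality, the last term is at most
$2^{-8}\int_{d\ge s/2}\rho^{5/3}+CMs^{-2}$. Iterating over $s,s/2,s/4,\dots$ gives
(\ref{k1}), because $\rho\in L^{5/3}$. \eop

From now on, $\Psi_\omega$ is the potential (\ref{Psi}) with
$\Omega=\{d<s\}$. It is harmonic in $\{d>s\}$, and $\Phi_\omega\le\Psi_\omega$.

\begin{theorem}[Screening]\label{screen}
Let $0<s\le1/2$. For every state $\omega$ and every $y$ with $d(y)\ge s$,
\[
|\Psi_\omega(y)|\le C_\alpha\,\frac{s^{-3}+s^4\cE(\omega)}{d(y)} .
\]
In particular, letting $|y|\to\infty$,
\begin{equation}\label{core}
\Big|Z-\int_{d<s}\rho_\omega\Big|\le C_\alpha\big(s^{-3}+s^4\cE(\omega)\big).
\end{equation}
\end{theorem}

\pf Throughout, $t\doteq s^{-3}\ge8$.

\smallskip\noindent\textit{Step 1: The upper bound.} Let $d(y)=|y-R_k|=s/2$. If
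$d(x)\ge s$, then $|x-y|\ge|x-R_k|/2$. Hence Lemma \ref{upper} and (\ref{k2}) give
$\Psi_\omega(y)\le C_\alpha(s^{-4}+s^3\cE(\omega))$. Comparing the subharmonic
function $\Psi_\omega$ with a multiple of $\sum_ks/|y-R_k|$ in $\{d>s/2\}$ proves
the upper bound.

By the same comparison in $\{d>s\}$, the lower bound follows once we show that
\begin{equation}\label{goal}
u(y)\doteq\inf_\omega\Big[\Psi_\omega(y)+\frac{\cE(\omega)}t\Big]
\ge-C_\alpha s^{-4}\qquad\text{for }d(y)=s .
\end{equation}

\smallskip\noindent\textit{Step 2: A barrier.} Apply (\ref{E*}) with an extra
nucleus of charge $\tau\doteq\max\{Z,t\}$ at $y$. As
$\omega(H_n)\le\cE(\omega)$, we get
$\tau\int\rho_\omega/|x-y|\le\cE(\omega)+C_1\tau^{7/3}$ with a universal
$C_1\ge1$. Thus
\[
u\ge V-C_1\tau^{4/3}.
\]
This proves (\ref{goal}) if $t\ge Z$. Assume $t<Z$ and put
$r_0\doteq\alpha Z^{-1/3}/(4C_1)\le s/4$. For $d\le2r_0$ we have
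$u\ge\alpha Z/(2d)$. Hence, for any $0<\kappa\le\alpha^4/(128C_1^3)$,
\begin{equation}\label{inner}
u\ge\kappa d^{-4}\qquad\text{on }\{r_0\le d\le2r_0\}.
\end{equation}
The value of $\kappa$ will be fixed in Step 5. Define
\[
h(x)\doteq\sum_k\Big(1+\frac{|x-R_k|^2}{s^2}\Big)^{-1/2},\qquad
b\doteq\kappa d^{-4}-\beta h,
\]
where $\beta\ge0$ is the smallest number for which $u\ge b$ on
$\{r_0\le d\le s\}$. On this set $2^{-1/2}\le h\le M$. Away from the nuclei, $b$
is subharmonic, because $d^{-4}=\max_k|x-R_k|^{-4}$ and $h$ is superharmonic. The
maximum principle in $\{d>s\}$, applied to each
$\Psi_\omega+\cE(\omega)/t-b$, therefore gives
\begin{equation}\label{bar}
\Psi_\omega+\frac{\cE(\omega)}t\ge b\qquad\text{on }\{d\ge r_0\},
\text{ for all states }\omega .
\end{equation}

It suffices to prove $\beta\le C_\alpha s^{-4}$, so assume $\beta>0$. Let
$0<\varepsilon\le1/8$, to be fixed in Step 4, and $0<\delta\le\beta/35$. By the
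minimality of $\beta$, there is a point $y$ with $r_0\le r\doteq d(y)\le s$ and
$u(y)\le b(y)+\delta$. By (\ref{inner}), $r>2r_0$. Put $\ell\doteq\varepsilon r$.
Then $d\ge r/2\ge r_0$ on $B(y,4\ell)$.

Now place a test charge at $y$, by setting
$w(x)\doteq t\,\mathbf 1_{\{d<s\}}(x)/|x-y|$. Then
$\cE^w(\omega)=\cE(\omega)+t\Psi_\omega(y)-tu(y)$. Consequently,
\begin{equation}\label{touch}
\Psi_\omega(y)+\frac{\cE(\omega)}t\le b(y)+\delta+\frac{\cE^w(\omega)}t
\qquad\text{for all states }\omega .
\end{equation}
Choose an eigenvector $\psi$ with $\cE^w(\psi)\le\delta$, and write
$\rho=\rho_\psi$.

\smallskip\noindent\textit{Step 3: The density near $y$ is large.} Let $R_k$ be a
nucleus nearest to $y$, and put $\tilde b\doteq\kappa|x-R_k|^{-4}-\beta h$. Then
$\tilde b\le b$ and $\tilde b(y)=b(y)$. On $B(y,\ell)$,
\[
\Delta\tilde b\ge\frac{12\kappa}{|x-R_k|^6}
+\frac{3\beta}{s^2}\Big(1+\frac{|x-R_k|^2}{s^2}\Big)^{-5/2}\ge cD,\qquad
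D\doteq\frac\kappa{r^6}+\frac\beta{s^2}.
\]
By (\ref{bar}) and (\ref{touch}), the mean of $\Psi_\psi$ over the sphere
$|x-y|=\ell$ exceeds $\Psi_\psi(y)$ by at least $c\ell^2D-2\delta$. By Newton's
theorem, this excess is at most $\int_{B(y,\ell)}\rho/|x-y|$. Since
$\ell^2D\ge\varepsilon^2r_0^2\beta s^{-2}$, we can choose $\delta$ in advance so
small that $2\delta\le c\ell^2D/2$. H\"older's inequality gives
\begin{equation}\label{hold}
\int_{B(y,\ell)}\frac{\rho}{|x-y|}\le
C\ell^{1/5}\Big(\int_{B(y,\ell)}\rho^{5/3}\Big)^{3/5},
\end{equation}
and therefore
\begin{equation}\label{low}
D\le C\Big(\ell^{-3}\int_{B(y,\ell)}\rho^{5/3}\Big)^{3/5}.
\end{equation}

\smallskip\noindent\textit{Step 4: The potential near $y$ is small.} Let $\omega$
be any state. Put $b_-\doteq\inf_{B(y,4\ell)}b$ and
\[
\mathcal N(x)\doteq\int_{B(y,4\ell)\cap\{d<s\}}\frac{\rho_\omega(z)}{|x-z|}\,dz,
\qquad G\doteq\Psi_\omega+\mathcal N+\frac{\cE(\omega)}t-b_- .
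\]
In $B(y,4\ell)$, the function $G$ is harmonic, and it is nonnegative by
(\ref{bar}). We estimate $\mathcal N(y)$ as in (\ref{hold}), and use (\ref{k1})
with $r/2$ in place of $s$. Since $r^3\le1/t$, this gives
\[
\mathcal N(y)\le C_\alpha\varepsilon^{1/5}r^{-4}\big(1+r^7\cE(\omega)\big)^{3/5}
\le C_\alpha\varepsilon^{1/5}\Big(r^{-4}+\frac{\cE(\omega)}t\Big).
\]
Also $b(y)-b_-\le C_\alpha\varepsilon(r^{-4}+\beta)$, because $|\nabla h|\le M/s$.
Harnack's inequality and (\ref{touch}) now show that, for $x\in B(y,2\ell)$,
\[
G(x)\le6G(y)\le6\delta+\frac{6\cE^w(\omega)}t
+C_\alpha\varepsilon^{1/5}\Big(r^{-4}+\beta+\frac{\cE(\omega)}t\Big).
\]
Fix $\varepsilon=\varepsilon(\alpha,\kappa)$ with
$C_\alpha\varepsilon^{1/5}\le\kappa$. We have
$\Phi_\omega\le\Psi_\omega\le G-\cE(\omega)/t+b_-$ and
$b_-\le\kappa r^{-4}-\beta/\sqrt2$. As $\kappa\le1/2$, $t\ge8$ and
$7\delta\le\beta/5$, the terms containing $\beta$ and $\cE(\omega)$ are absorbed,
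and
\begin{equation}\label{small}
\Phi_\omega(x)\le2\kappa r^{-4}+\cE^w(\omega)-\delta\qquad
\text{for }x\in B(y,2\ell).
\end{equation}

\smallskip\noindent\textit{Step 5: Counting the electrons near $y$.} Let
$0\le g\le1$ be Lipschitz and supported in $B(y,2\ell)$. Lemma \ref{sumrule} (i),
together with (\ref{small}) for $\omega=\psi_x$, gives
\[
\frac12\Tr[-\Delta\,g\gamma_\psi g]\le
\int g^2\rho\,\Big(2\kappa r^{-4}+\frac t{|x-y|}\Big)
+\frac12\int|\nabla g|^2\rho .
\]
By (\ref{LT}) and Young's inequality,
\[
\int(g^2\rho)^{5/3}\le CF+C\int|\nabla g|^2\rho,\qquad
F\doteq\ell^3\big[(\kappa r^{-4})^{5/2}+(t/\ell)^{5/2}\big].
\]
Put $\ell_i\doteq(2-2^{-i})\ell$ and $I_i\doteq\int_{B(y,\ell_i)}\rho^{5/3}$. Take
$g=1$ on $B(y,\ell_i)$ and $g=0$ outside $B(y,\ell_{i+1})$, with
$|\nabla g|\le2^{i+1}/\ell$. Another use of Young's inequality gives
\[
I_i\le CF+2^{-6}I_{i+1}+C\,2^{5i}\ell^{-2}.
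\]
The $I_i$ are bounded, so iteration yields $I_0\le C(F+\ell^{-2})$. Combining this
with (\ref{low}), we obtain
\[
\frac\kappa{r^6}+\frac\beta{s^2}\le
C_2\Big[\frac{\kappa^{3/2}}{r^6}+\Big(\frac t{\varepsilon r}\Big)^{3/2}
+\frac1{(\varepsilon r)^3}\Big].
\]
The constant $C_2$ is universal. In particular, it does not depend on $\kappa$ or
$\varepsilon$. Fix $\kappa=\kappa(\alpha)$ with $C_2\kappa^{1/2}\le1/2$. Then the
first term on the right is at most $\kappa r^{-6}/2$. By Young's inequality, the
other two add up to at most $\kappa r^{-6}/2+C_\alpha t^2$. Hence
$\beta\le C_\alpha s^2t^2=C_\alpha s^{-4}$, and (\ref{goal}) follows. \eop

\section{Bound on $N-Z$}\label{sec.main}

Theorem \ref{screen} holds in all states. It therefore applies to the conditional
states $\psi_x$ that appear in Lemma \ref{outer}, and we arrive at the main
result.

\begin{theorem}[Bound on the Excess Charge]\label{th.main}
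If $E$ is an eigenvalue of $H_N$, then
\[
N\le Z+C_\alpha\Big[(1+E-E_*)^{3/7}+R^{1/2}(1+E-E_*)^{1/2}\Big].
\]
\end{theorem}

\pf Let $\psi$ be a normalized eigenvector for $E$, and $\rho\doteq\rho_\psi$. Put
\[
s\doteq\tfrac12(1+E-E_*)^{-1/7},\qquad S\doteq4(R+s),
\]
so that $\cE(\psi)\le s^{-7}$. Write $N=\nu_0+\nu_1+\nu$, where
\[
\nu_0\doteq\int_{d<s}\rho,\qquad\nu_1\doteq\int_{d\ge s,\ |x|<2S}\rho,\qquad
\nu\doteq\int_{|x|\ge2S}\rho .
\]
By (\ref{core}), $\nu_0\le Z+C_\alpha s^{-3}$. By (\ref{count}) and (\ref{k1}),
\[
\nu_1\le1+C_\alpha\sqrt{Ss^{-7}}\le C_\alpha\big(s^{-3}+R^{1/2}s^{-7/2}\big).
\]

It remains to bound $\nu$. If $|x|\ge S$, then $d\ge|x|/4\ge s$ on $B(x,|x|/2)$.
Theorem \ref{screen} and the gradient estimate for harmonic functions give
$|x|^2|\nabla\Psi_\omega(x)|\le C_\alpha(s^{-3}+s^4\cE(\omega))$ for every state.
Thus Lemma \ref{outer} yields
\begin{equation}\label{nu}
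\nu(\nu-1)\le C_\alpha\int_{|x|\ge S}
\big(s^{-3}+s^4\cE(\psi_x)\big)\rho(x)\,dx .
\end{equation}
Take $0\le g\le1$ with $g=0$ for $|x|\le S/2$, $g=1$ for $|x|\ge S$, and
$|\nabla g|\le2/S$. On its support, $d\ge s$. There Lemma \ref{upper}, with
$t=s^{-3}$, gives $\Phi_{\psi_x}(x)\le Cs^{-4}+\cE(\psi_x)/8$. By Lemma
\ref{sumrule} (i) with $w=0$,
\[
\int g^2\rho\,\cE(\psi_x)\,dx\le C\big(\cE(\psi)+s^{-4}\big)(\nu_1+\nu)
\le Cs^{-7}(\nu_1+\nu).
\]
Inserting this into (\ref{nu}), we find
$\nu(\nu-1)\le C_\alpha s^{-3}(\nu_1+\nu)$, and so
$\nu\le\nu_1+C_\alpha s^{-3}$. The bounds on $\nu_0$, $\nu_1$ and $\nu$ add up to
the claim. \eop

Solving for $E$, we obtain an interval free of eigenvalues at the bottom of the
continuous spectrum of a negative ion.

\begin{corollary}[Absence of Embedded Eigenvalues]\label{cor.emb}
There are universal constants $c,C>0$ such that an atom with $N\ge Z+C$ electrons
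has no eigenvalue in
\[
\big(-\infty,\ E_*+c\,(N-Z)^{7/3}\big].
\]
For every $\cE\ge0$, a molecule with
$N>Z+C_\alpha(1+R^{1/2})(1+\cE)^{1/2}$ electrons has no eigenvalue in
$(-\infty,E_*+\cE]$.
\end{corollary}

\section{Appendix}\label{app}

\subsection{Proof of Lemma \protect\ref{virial}}\label{app.vir}

Let $A\doteq\sum_j\big(X(x_j)\cdot\nabla_j+\frac12\operatorname{div}X(x_j)\big)$.
The field $X$ and its first two derivatives are bounded. For
$\phi\in C_c^\infty(\mathbb R^{3N})$, with values in the spin space, integration by
parts gives
\begin{align*}
2\operatorname{Re}\langle A\phi|(H_N-E)\phi\rangle
={}&\sum_j\int\Big(\overline{\nabla_j\phi}\cdot DX(x_j)\nabla_j\phi
-\frac14\Delta\operatorname{div}X(x_j)\,|\phi|^2\Big)\\
&+\int\Big(\sum_j(X\cdot\nabla V)(x_j)+\sum_{i<j}J_X(x_i,x_j)\Big)|\phi|^2 .
\end{align*}
With $r=|x|$, we have
$\Delta\operatorname{div}X=\varphi'''+4\varphi''/r$. The matrix $DX$ has the radial
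eigenvalue $\varphi'\ge0$ and the tangential eigenvalue $\varphi/r\ge0$. As in
\cite{LL}, we use the identity
\[
\int_0^\infty\varphi'\,|\partial_r\phi|^2\,r^2dr
=\int_0^\infty\varphi'\,\Big|\partial_r\phi+\frac\phi r\Big|^2r^2dr
+\int_0^\infty\frac{\varphi''}r\,|\phi|^2\,r^2dr .
\]
It shows that the first sum on the right is at least
$-\frac14\sum_j\int\varphi'''(|x_j|)|\phi|^2$. By Hardy's inequality, both sides of
the resulting estimate are continuous in the $H^2$-norm. It therefore holds for
$\phi=\psi$, where the left side vanishes if $E$ is the eigenvalue. \eop

\subsection{Proof of Lemma \protect\ref{pair}}\label{app.pair}

With $r=|x|$ and $r'=|y|$, a direct calculation gives
\[
J(x,y)=\frac{r+r'}{2|x-y|}\Big(1+\frac{(r-r')^2}{|x-y|^2}\Big)\ge\frac12 .
\]

For the second bound, let $\theta$ be the angle between $x$ and $y$, and
$\tau\doteq\min\{r,r'\}/\max\{r,r'\}$. With $P_l$ the Legendre polynomials, define
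\[
J_\lambda(x,y)\doteq\sum_{l\ge0}\lambda^l
\big((l+1)\tau^l-l\tau^{l+1}\big)P_l(\cos\theta).
\]
Since $J=-(r^2\partial_r+r'^2\partial_{r'})|x-y|^{-1}$, the multipole expansion
shows that $J=J_1$ for $\tau<1$.

The term $l=0$ equals $1$. For $l\ge1$, write $\tau=\mathrm e^{-|v|}$ with
$v=\ln r-\ln r'$. As a function of $v$, the bracket has the Fourier transform
\[
2l(l+1)\Big(\frac1{l^2+\xi^2}-\frac1{(l+1)^2+\xi^2}\Big)\ge0 .
\]
By the addition theorem, $P_l(\cos\theta)$ is a positive semidefinite kernel.
Hence so is $J_\lambda-1$. As $J_\lambda(x,x)=1/(1-\lambda)$, we obtain
\[
\sum_{i\ne j}J_\lambda(x_i,x_j)\ge N^2-\frac N{1-\lambda}.
\]

It remains to show that $\sqrt\lambda J_\lambda\le J$. By continuity we may assume
$\tau<1$. Put $z\doteq\lambda\tau$, $\mathcal D\doteq z\partial_z$ and
$G\doteq(1-2z\cos\theta+z^2)^{-1/2}$. Then $J_\lambda=G+(1-\tau)\mathcal DG$. Also
$(2\mathcal D+1)G=\mathcal P$, where $\mathcal P\doteq(1-z^2)G^3>0$. Therefore
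\[
2\sqrt\lambda\,\partial_\lambda\big(\sqrt\lambda J_\lambda\big)
=\mathcal P+(1-\tau)\mathcal D\mathcal P .
\]
From $G\ge1/(1+z)$ we get
$\mathcal DG/G=\frac12(\mathcal P/G-1)\ge-z/(1+z)$, and so
\[
\frac{\mathcal D\mathcal P}{\mathcal P}
=-\frac{2z^2}{1-z^2}+3\,\frac{\mathcal DG}G\ge-\frac{3z-z^2}{1-z^2}.
\]
Since $0\le1-\tau\le1-z$, it follows that
\[
1+(1-\tau)\frac{\mathcal D\mathcal P}{\mathcal P}
\ge1-\frac{3z-z^2}{1+z}=\frac{(1-z)^2}{1+z}\ge0 .
\]
Thus $\sqrt\lambda J_\lambda$ increases with $\lambda$, and is at most $J_1=J$.
\eop

\subsection{Proof of Lemma \protect\ref{sumrule}}\label{app.sum}

Let $E$ be the eigenvalue of $\psi$, so that $E=E^w_*+\cE^w(\psi)$.

(i) The case $n=0$ is trivial. Otherwise, insert
\[
H^w_n=-\frac12\Delta_1+H^w_{n-1}
-\Big(V(x_1)+w(x_1)-\sum_{j\ge2}\frac1{|x_1-x_j|}\Big)
\]
into $n\operatorname{Re}\langle g(x_1)^2\psi|(H^w_n-E)\psi\rangle=0$. The first
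term contributes
$\frac12\Tr[-\Delta\,g\gamma_\psi g]-\frac12\int|\nabla g|^2\rho$. The operator
$H^w_{n-1}-E$ contributes $\int g^2\rho\,[\cE^w(\psi_x)-\cE^w(\psi)]$. The last
term contributes $-\int g^2\rho\,[\Phi_{\psi_x}(x)+w(x)]$.

(ii) We use the familiar anticommutator sum rule. Let
$H^w\doteq\bigoplus_nH^w_n$ on Fock space, and let $a_x$ annihilate an electron
with spin up at $x$. For a normalized $f\in C_c^\infty(\mathbb R^3)$ put
$a\doteq\int\overline{f(x)}\,a_x\,dx$. The canonical anticommutation relations give
\begin{align*}
\big\langle\psi\big|\{a,[H^w,a^*]\}\psi\big\rangle
={}&\frac12\|\nabla f\|_2^2-\int(\Phi_\psi+w)|f|^2\\
&-\iint\frac{f(x)\overline{f(y)}\,\langle a_x\psi|a_y\psi\rangle}{|x-y|}\,dx\,dy .
\end{align*}
The double integral is nonnegative, because the Coulomb kernel is of positive
type. Put $T\doteq H^w-E^w_*\ge0$. Since $\psi$ is an eigenvector, the left side
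equals
\[
\langle a^*\psi|(H^w-E)a^*\psi\rangle-\langle a\psi|(H^w-E)a\psi\rangle
\ge-\cE^w(\psi)-\langle a\psi|Ta\psi\rangle .
\]
For $f(x)=g(x)\mathrm e^{ip\cdot x}$ with $|p|\le p_0$, we conclude that
\[
\int(\Phi_\psi+w)g^2-\frac{p_0^2+\|\nabla g\|_2^2}2-\cE^w(\psi)
\le\|T^{1/2}a\psi\|^2 .
\]
Integrate over $|p|\le p_0$ with the measure $(2\pi)^{-3}dp$. By Plancherel's
theorem, the integral of the right side is at most
\[
\int g(x)^2\,\|T^{1/2}a_x\psi\|^2\,dx\le\int g^2\rho\,\cE^w(\psi_x)\,dx .
\]
\eop

\begin{thebibliography}{99}

\bibitem{BPL} V. Bach, W. de Siqueira Pedra, S. N. Lakaev, Bounds on the pure
point spectrum of lattice Schr\"odinger operators, arXiv preprint (2017).

\bibitem{BeLi} R. Benguria, E. H. Lieb, Proof of the stability of highly negative
ions in the absence of the Pauli principle, Phys. Rev. Lett. 50 (1983),
1771--1774.

\bibitem{BrLi} H. Brezis, E. H. Lieb, Long range atomic potentials in
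Thomas--Fermi theory, Commun. Math. Phys. 65 (1979), 231--246.

\bibitem{CFKS} H. L. Cycon, R. G. Froese, W. Kirsch, B. Simon,
\textit{Schr\"odinger Operators}, Springer, 1987.

\bibitem{FS} C. Fefferman, L. Seco, Asymptotic neutrality of large ions, Commun.
Math. Phys. 128 (1990), 109--130.

\bibitem{FH} R. Froese, I. Herbst, Exponential bounds and absence of positive
eigenvalues for $N$-body Schr\"odinger operators, Commun. Math. Phys. 87 (1982),
429--447.

\bibitem{GP} H. Grosse, L. Pittner, On the number of unnatural parity bound states
of the $\mathrm H^-$ ion, J. Math. Phys. 24 (1983), 1142--1147.

\bibitem{HO} T. Hoffmann-Ostenhof, A comparison theorem for differential
inequalities with applications in quantum mechanics, J. Phys. A 13 (1980),
417--424.

\bibitem{LL} E. Lenzmann, M. Lewin, Dynamical ionization bounds for atoms, Anal.
PDE 6 (2013), 1183--1211.

\bibitem{Le} M. Lewin, Some open mathematical problems concerning charged quantum
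particles, C. R. Physique 26 (2025), 369--380.

\bibitem{Li} E. H. Lieb, Bound on the maximum negative ionization of atoms and
molecules, Phys. Rev. A 29 (1984), 3018--3028.

\bibitem{LS} E. H. Lieb, R. Seiringer, \textit{The Stability of Matter in Quantum
Mechanics}, Cambridge University Press, 2010.

\bibitem{LSST} E. H. Lieb, I. M. Sigal, B. Simon, W. Thirring, Approximate
neutrality of large-$Z$ ions, Commun. Math. Phys. 116 (1988), 635--644.

\bibitem{OAI} OpenAI, preprints on the ionization conjecture (entry 263),
\texttt{github.com/openai/math}, 2026.

\bibitem{RSZ} E. A. Rakhmanov, E. B. Saff, Y. M. Zhou, Minimal discrete energy on
the sphere, Math. Res. Lett. 1 (1994), 647--662.

\bibitem{Ru} M. B. Ruskai, Absence of discrete spectrum in highly negative ions
II, Commun. Math. Phys. 85 (1982), 325--327.

\bibitem{SSS} L. Seco, I. M. Sigal, J. P. Solovej, Bound on the ionization energy
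of large atoms, Commun. Math. Phys. 131 (1990), 307--315.

\bibitem{Si} I. M. Sigal, Geometric methods in the quantum many-body problem.
Nonexistence of very negative ions, Commun. Math. Phys. 85 (1982), 309--324.

\bibitem{So} J. P. Solovej, The ionization conjecture in Hartree--Fock theory,
Ann. of Math. 158 (2003), 509--576.

\bibitem{Xie} Y. Xie, What the machine invented: mining new mathematical
instruments from OpenAI's October 2026 release of AI-generated mathematics,
arXiv:2610.17090.

\end{thebibliography}

\end{document}
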